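\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\fA}{\mathfrak A}
\newcommand{\BH}{\mathcal B(\mathcal H)}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Hyperreflexivity of subnormal operators]{Hyperreflexivity of subnormal operators and of isometric functional calculi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fA$ be a weak* closed subalgebra of $L^\infty(\mu)$ whose inner functions generate $L^\infty(\mu)$. We consider the distance from an operator to an isometric compression of $\fA$. Using an expectation obtained as a generalized limit along the inner functions, we show that every such compression is hyperreflexive, with a universal constant. As an application, every subnormal operator is hyperreflexive with constant at most $6$. The same holds for families of commuting isometries and for spherical isometries. A contraction, or a commuting pair of contractions, with an isometric weak* continuous $H^\infty$ functional calculus is hyperreflexive with constant at most $4$.
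\end{abstract}

\maketitle

\section{Introduction}

A theorem of Sarason \cite{sar1} says that an operator on $H^2(\mathbb T)$ which preserves all invariant subspaces of the unilateral shift is an analytic Toeplitz operator. In other words, the shift is reflexive. Olin and Thomson \cite{ot} extended this to all subnormal operators, and Brown and Chevreau \cite{bc} to all contractions with an isometric $H^\infty$ functional calculus. These theorems have a natural quantitative form. Let $\cA\subseteq\BH$ be a unital algebra with lattice of invariant projections $\operatorname{Lat}\cA$, and put
\begin{equation}\label{beta}
\begin{split}
\beta(X,\cA)&=\sup\{\|(I-Q)XQ\|: Q\in\operatorname{Lat}\cA\}\\
&=\sup\{|\langle Xx,y\rangle|:\ \|x\|,\|y\|\le1,\ y\perp\cA x\}.
\end{split}
\end{equation}
The algebra is reflexive if $\beta(X,\cA)=0$ implies $X\in\cA$. It is \emph{hyperreflexive} if there is a constant $\kappa$ such that
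\begin{equation}\label{hyp}
\dist(X,\cA)\le\kappa\,\beta(X,\cA),\qquad\forall X\in\BH.
\end{equation}
The least such constant is denoted by $\kappa(\cA)$. An operator, or a family of operators, is hyperreflexive if the $\sigma$-weakly closed unital algebra that it generates is hyperreflexive.

Arveson \cite{arv} proved \eqref{hyp} for nest algebras with $\kappa=1$. Rosenoer \cite{ros} proved it for normal operators and abelian von Neumann algebras with $\kappa\le3$, and Davidson \cite{dav} for the unilateral shift with $\kappa\le19$. This leads to the following problem.
\begin{center}
\emph{Is every subnormal operator hyperreflexive?}
\end{center}
To our knowledge only special cases have been settled. Kli\'s and Ptak treated quasinormal operators \cite{kp1} and lowered the constant for the shift to $13$ \cite{kp2}. Isometries and row isometries are treated by Fuller and Kennedy \cite{fk}. Bercovici \cite{ber3} obtained $\kappa\le3$ for algebras with the factorization property $X_{0,1}$, which the Bergman shift has and the unilateral shift does not. In several variables, reflexivity is known for commuting isometries \cite{ber2} and for spherical isometries \cite{did}. For general isometric functional calculi on the bidisc or the ball, the theorems on invariant subspaces that we know require further hypotheses, such as stability, subnormality or a rich spectrum (cf.\ \cite{bl,esc1,esc2,ko}).

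Our starting point is the method by which Ji \cite{ji}, following \cite{arv}, obtains a Corona theorem for type 1 subdiagonal algebras. It has two ingredients. One is a distance formula. The other is an expectation, defined as a Banach limit along the shifts that the algebra provides, which replaces an operator by its symbol (\cite[Theorem 4.15 and Proposition 5.1]{ji}). Arveson's expectation also underlies \cite{dav}. For a subnormal operator the available shifts need not be isometric, and such a limit sees only a part of the boundary. We construct the expectation on that part. On the remaining part we factor functionals through vectors which hardly interact with any given ones. The two constructions together answer the problem affirmatively, and they apply equally in several variables. We first fix some notions.

All Hilbert spaces on which our algebras act are complex and separable, and $[S]$ is the closed linear span of a set $S$. Let $(\Omega,\mu)$ be a probability space and $L^p=L^p(\mu)$. Let $\cK$ carry a normal unital $*$-representation of $L^\infty$, written as multiplication. For $x,y\in\cK$ define $x\cdot y\in L^1$ by
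$$\langle fx,y\rangle=\int f\,(x\cdot y)\,d\mu,\qquad\forall f\in L^\infty,$$
and put $|x|=(x\cdot x)^{1/2}$. Then $|x\cdot y|\le|x||y|$ and $(fx)\cdot(gy)=f\bar g\,(x\cdot y)$. If $f$ is measurable and $f|x|\in L^2$, then $fx$ is defined by truncating $f$ and passing to the limit, and these rules persist. Every closed $L^\infty$-invariant subspace $\cR$ contains a vector $r$ such that $|r|$ is the indicator of a set off which $|k|=0$ for all $k\in\cR$. We call this set the \emph{support} of $\cR$. To find $r$, take a dense sequence $(k_n)$ in $\cR$, let $E_n$ be the set where $n$ is the first index with $|k_n|>0$, and put $r=\sum_n\chi_{E_n}|k_n|^{-1}k_n$.

Let $\fA\subseteq L^\infty$ be a weak* closed unital subalgebra. For $h\in L^1$ put
$$\|h\|_*=\sup\Big\{\Big|\int\varphi h\,d\mu\Big|:\varphi\in\fA,\ \|\varphi\|_\infty\le1\Big\},$$
and write $h\equiv h'$ if $\|h-h'\|_*=0$. By duality, $\|h\|_*=\inf\{\|e\|_1:e\equiv h\}$. The unimodular functions form an abelian group $\cG$. The elements of $\Sigma=\cG\cap\fA$ are the \emph{inner functions}. We direct $\Sigma$ by declaring $\theta\le\theta'$ when $\theta'\in\theta\Sigma$, and $\lim_\theta$ refers to this direction.

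Let $\cH\subseteq\cK$ be a closed subspace with projection $P$, and put $T_fx=P(fx)$ for $f\in L^\infty$ and $x\in\cH$. We use the following conditions.

(i) $\Sigma$ generates $L^\infty$ as a von Neumann algebra.

(ii) The map $\varphi\mapsto T_\varphi$ is multiplicative and isometric on $\fA$.

(iii) $\fA$ contains no nonzero ideal of $L^\infty$.

\noindent
Under (ii) we call $\cA=\{T_\varphi:\varphi\in\fA\}$ an \emph{isometric compression} of $\fA$. It is $\sigma$-weakly closed by the Krein--\v Smulian theorem. For $x,y\in\cH$ we have $y\perp\cA x$ exactly when $x\cdot y\equiv0$. We write $\beta(X)=\beta(X,\cA)$. The representation on $\cK$ need not be faithful, so we may and do assume that $\cK=[L^\infty\cH]$.

In Section 2 we construct the expectation. In Section 3 we factor weak* continuous functionals on $\cA$ and show that a pair of vectors which almost annihilates $\cA$ is close to a pair which annihilates it. In Section 4 we prove that $\kappa(\cA)\le6$ under (i) and (ii), and that $\kappa(\cA)\le4$ if (iii) holds as well. Section 5 contains the applications to isometric functional calculi, subnormal operators and commuting isometries. In particular, the constant for the unilateral shift is at most $2+\sqrt2$.

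Several devices come from the theory of dual algebras. Successive correction of a pair of vectors goes back to Brown \cite{bro}. The residual subspaces are those of Sz.-Nagy and Foias \cite{snf}, and their use in factorization follows Bercovici \cite{ber1}, Chevreau \cite{che} and Chevreau, Exner and Pearcy \cite{cep}. Cancelling a vector functional against an almost orthogonal copy is the idea of \cite{ber3}.

\section{An expectation determined by the inner functions}

In Sections 2 and 3 we assume (i), (ii) and (iii). By (i), the span of the functions $\bar\theta\theta'$ with $\theta,\theta'\in\Sigma$ is weak* dense in $L^\infty$. Hence a closed subspace of $\cK$, or a weak* closed subspace of $L^\infty$, is $L^\infty$-invariant as soon as it is invariant under $\theta$ and $\bar\theta$ for all $\theta\in\Sigma$.

\begin{lemma}\label{l21}
For every $h\in L^1$, $\lim_\theta\|\theta h\|_*=0$.
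\end{lemma}

\begin{proof}
The weak* closed space $\bigcap_\theta\theta\fA$ is invariant under the inner functions and their conjugates. It is therefore an ideal of $L^\infty$, and it is zero by (iii). If $B$ is the closed unit ball of $\fA$, then the weak* compact sets $\theta B$ decrease to $\{0\}$. So they are eventually contained in any given neighborhood $\{f:|\int fh\,d\mu|<\varepsilon\}$ of $0$.
\end{proof}

Put $\cD_+=[\fA\cH]\ominus\cH$ and $\cD_-=\cK\ominus[\fA\cH]$, so that
$$\cK=\cD_-\oplus\cH\oplus\cD_+.$$
Multiplicativity gives $P\varphi(I-P)\psi x=0$ for $\varphi,\psi\in\fA$ and $x\in\cH$. Thus $\cD_+$ and $\cH\oplus\cD_+$ are invariant under $\fA$, while $\cD_-$ and $\cD_-\oplus\cH$ are invariant under the conjugates of functions in $\fA$. The subspaces $\bar\theta\cD_+$ and $\theta\cD_-$ increase with $\theta$. The \emph{residual subspaces}
\begin{equation}\label{res}
\cR_+=\Big(\bigcup_{\theta}\bar\theta\cD_+\Big)^\perp,\qquad
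\cR_-=\Big(\bigcup_{\theta}\theta\cD_-\Big)^\perp
\end{equation}
are $L^\infty$-invariant, and $\cR_\pm\perp\cD_\pm$.

\begin{lemma}\label{l22}
Let $k_\pm\in\cR_\pm$ and $x\in\cH$.

(1) $\lim_\theta\dist(\theta^jk_+,\cH)=\lim_\theta\dist(\bar\theta^jk_-,\cH)=0$ for every $j\ge1$.

(2) $x\cdot(Pk_+)\equiv x\cdot k_+$ and $(Pk_-)\cdot x\equiv k_-\cdot x$.
\end{lemma}

\begin{proof}
(1) The subspaces $\bar\theta\cD_-$ decrease. Their intersection is $L^\infty$-invariant and orthogonal to $\cH$, hence it is zero. Since $\theta k_+\perp\cD_+$, the number $\dist(\theta k_+,\cH)$ is the norm of the projection of $k_+$ onto $\bar\theta\cD_-$. So it decreases to $0$. As $\theta^j\ge\theta$, the first limit follows. For the second, use the subspaces $\theta\cD_+$ in the same way.

(2) For $\varphi\in\fA$ we have $(I-P)\varphi x\in\cD_+$ and $(I-P)\bar\varphi x\in\cD_-$. Therefore $\langle\varphi x,Pk_+\rangle=\langle\varphi x,k_+\rangle$ and $\langle Pk_-,\bar\varphi x\rangle=\langle k_-,\bar\varphi x\rangle$.
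\end{proof}

Let $\Omega_+$ be the support of $\cR_+$, and let $\Omega_-$ be the part of the support of $\cR_-$ outside $\Omega_+$. Denote their indicators by $\chi_\pm$ and put $\chi=\chi_++\chi_-$. Then
\begin{equation}\label{off}
(1-\chi)\cK\perp\cR_+,\qquad(1-\chi)\cK\perp\cR_-.
\end{equation}
If $\cH$ is invariant under $\fA$, then $\cR_+=\cK$ and so $\chi_-=0$. Choose $r_\pm\in\cR_\pm$ with $|r_\pm|=\chi_\pm$ and put
$$v_\theta=\theta r_++\bar\theta r_-,\qquad\theta\in\Sigma.$$
Note that $|v_\theta|=\chi$.

Fix an ultrafilter on $\Sigma$ containing all the tails, and an invariant mean on the discrete abelian group $\cG$. For a bounded function $F(\theta,w)$ on $\Sigma\times\cG$, let $\Lambda F$ be obtained by taking first the ultrafilter limit in $\theta$ and then the mean in $w$. Then $\Lambda$ is a state, and it is unchanged by any substitution $w\mapsto w_0w$ with $w_0\in\cG$. The next proposition is our counterpart of the expectations in \cite{arv} and \cite[Theorem 4.15]{ji}.

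\begin{proposition}\label{p23}
There is a positive linear contraction $\Psi:\BH\to\chi L^\infty$ such that
\begin{equation}\label{Psi}
\Lambda\langle XP(fwv_\theta),P(gwv_\theta)\rangle=\int\Psi(X)f\bar g\,d\mu,\qquad\forall f,g\in L^2.
\end{equation}
Moreover, $\Psi(T_\varphi)=\chi\varphi$ for all $\varphi\in L^\infty$.
\end{proposition}

\begin{proof}
The left side of \eqref{Psi} is a sesquilinear form bounded by $\|X\|\|\chi f\|_2\|\chi g\|_2$. It is unchanged when $f$ and $g$ are multiplied by the same element of $\cG$. The operator on $L^2$ which represents it therefore commutes with $L^\infty$, and so is multiplication by a function $\Psi(X)\in\chi L^\infty$. Linearity and positivity are clear. The last assertion holds because $\dist(fwv_\theta,\cH)\to0$ for fixed $f$ and $w$, by Lemma \ref{l22}(1).
\end{proof}

The following lemma subtracts a prescribed function from $x\cdot y$. The expectation records the effect of this on $\langle Xx,y\rangle$.

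\begin{lemma}\label{l24}
Let $x,y\in\cH$ and $e\in\chi L^1$. Put $c=x\cdot r_+$, $d=y\cdot r_-$, $E=\{e\ne0\}$ and
$$s=\chi_E\,(|e|+|c|^2+|d|^2)^{1/2}.$$
There are vectors $\xi=\xi(\theta,w)$ and $\eta=\eta(\theta,w)$ in $\cK$, for $\theta\in\Sigma$ and $w\in\cG$, such that

(1) $\|\xi-x\|\le2\|s\|_2$ and $\|\eta-y\|\le2\|s\|_2$;

(2) $\lim_\theta\|(P\xi)\cdot(P\eta)-(x\cdot y-e)\|_*=0$ for every $w\in\cG$;

(3) $\Lambda(\|\xi\|^2+\|\eta\|^2)=\|x\|^2+\|y\|^2+\|s\|_2^2+\|e\|_1$;

(4) $\Lambda\langle XP\xi,P\eta\rangle=\langle Xx,y\rangle-\int\Psi(X)e\,d\mu$ for every $X\in\BH$.
\end{lemma}

\begin{proof}
The function $c$ vanishes off $\Omega_+$ and $d$ vanishes off $\Omega_-$. Define $f,g,\alpha,\gamma$ to be $0$ off $E$, and on $E$ by
$$
\begin{array}{lllll}
f=s,& g=-\bar e/s,&\alpha=-\bar c/s,&\gamma=0&\quad\text{on }E\cap\Omega_+,\\[2pt]
f=-e/s,& g=s,&\alpha=0,&\gamma=-\bar d/s&\quad\text{on }E\cap\Omega_-.
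\end{array}
$$
Then $f\bar g=-e$ and $|\alpha|,|\gamma|<1$. On $E\cap\Omega_+$ we have $s^2-|c|^2=|e|$, and hence
\begin{equation}\label{geo}
\frac{|g|}{1-|\alpha|}=s+|c|\le2s,\qquad\frac{|g|^2}{1-|\alpha|^2}=|e|.
\end{equation}
The same holds on $E\cap\Omega_-$ with $f,\gamma,d$ in place of $g,\alpha,c$. Put
$$\tilde f=\frac{fw}{1-\gamma w\bar\theta},\qquad
\tilde g=\frac{gw}{1-\alpha w\theta},\qquad
\xi=x+\tilde fv_\theta,\qquad\eta=y+\tilde gv_\theta.$$
By \eqref{geo}, $|\tilde f|,|\tilde g|\le2s$, which proves (1).

Expanding the denominators gives $\xi=x+\sum_{k\ge0}\xi_k$ and $\eta=y+\sum_{k\ge0}\eta_k$, where
$$\xi_k=f\gamma^kw^{k+1}\bar\theta^kv_\theta,\qquad\eta_k=g\alpha^kw^{k+1}\theta^kv_\theta.$$
The tails starting at $k=n$ have norms at most $\|2s\gamma^n\|_2$ and $\|2s\alpha^n\|_2$. So both series converge uniformly in $(\theta,w)$. For $k\ge1$ we have
\begin{equation}\label{terms}
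\xi_k=\bar\theta^{k+1}f\gamma^kw^{k+1}r_-,\qquad\eta_k=\theta^{k+1}g\alpha^kw^{k+1}r_+.
\end{equation}
Lemma \ref{l22}(1) now shows that $\|\xi-P\xi\|\to0$ and $\|\eta-P\eta\|\to0$ for fixed $w$.

Next,
$$\xi\cdot\eta=x\cdot y+\overline{\tilde g}\,(x\cdot v_\theta)+\tilde f\,(v_\theta\cdot y)+\tilde f\,\overline{\tilde g}.$$
On $E\cap\Omega_+$ the second and fourth terms add up to
$$\overline{\tilde g}\,(\bar\theta c+sw)=\overline{\tilde g}\,sw\,(1-\bar\alpha\bar w\bar\theta)=s\bar g=-e.$$
On $E\cap\Omega_-$ the third and fourth terms add up to
$$\tilde f\,(\bar\theta\bar d+s\bar w)=\tilde f\,s\bar w\,(1-\gamma w\bar\theta)=fs=-e.$$
Consequently
$$\xi\cdot\eta=x\cdot y-e+\theta\big(fw\,(r_+\cdot y)+\bar g\bar w\,(x\cdot r_-)\big).$$
The function in the large parentheses lies in $L^1$ and does not depend on $\theta$. So (2) follows from Lemma \ref{l21}.

Let $\lambda\in\mathbb T$. Replacing $w$ by $\lambda w$ multiplies $\xi_k$ and $\eta_k$ by $\lambda^{k+1}$ and fixes $x$ and $y$. By the invariance of $\Lambda$, all mixed terms in $\Lambda\|\xi\|^2$ and $\Lambda\|\eta\|^2$ vanish. Since $\sum_k(|f\gamma^k|^2+|g\alpha^k|^2)=s^2+|e|$ by \eqref{geo}, we get (3). For the same reason,
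$$\Lambda\langle XP\xi,P\eta\rangle=\langle Xx,y\rangle+\sum_{k\ge0}\Lambda\langle XP\xi_k,P\eta_k\rangle.$$
Now multiply $w$ by $\lambda$ on $\Omega_-$ only. For $k\ge1$ this multiplies $\xi_k$ by $\lambda^{k+1}$ and fixes $\eta_k$, by \eqref{terms}. So only the term $k=0$ survives. By \eqref{Psi} it equals $\int\Psi(X)f\bar g\,d\mu=-\int\Psi(X)e\,d\mu$.
\end{proof}

\section{Factorization of functionals on isometric compressions}

We turn to the part of $\Omega$ that $\Psi$ does not see. For $\theta\in\Sigma$ and a finite set $F\subseteq\cH$, define seminorms on $\cH$ by
\begin{align*}
q_\theta(\xi)&=\big(\|\chi\xi\|^2+\dist(\theta\xi,\cH)^2+\dist(\bar\theta\xi,\cH)^2\big)^{1/2},\\
p_F(\xi)&=\|\chi\xi\|+\sum_{x\in F}\big(\|x\cdot\xi\|_*+\|\xi\cdot x\|_*\big).
\end{align*}
We need vectors for which $p_F$ is small. It is easier to work with $q_\theta$, whose square is a quadratic form.

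\begin{lemma}\label{l31}
For every finite $F\subseteq\cH$ there are a constant $C_F$ and numbers $\varepsilon_\theta$ with $\lim_\theta\varepsilon_\theta=0$ such that
$$p_F(\xi)\le C_F\,q_\theta(\xi)+\varepsilon_\theta\|\xi\|,\qquad\forall\xi\in\cH,\ \forall\theta\in\Sigma.$$
\end{lemma}

\begin{proof}
Let $x\in F$, and let $k$ be the projection of $(1-\chi)x$ onto $\bar\theta\cD_+$. Take $\varphi$ in the unit ball of $\fA$. Since $\varphi\theta k\in\cD_+$ is orthogonal to $\cH$,
$$|\langle\varphi k,\xi\rangle|=|\langle\varphi\theta k,\theta\xi\rangle|\le\|x\|\dist(\theta\xi,\cH).$$
Also $|\langle\varphi\chi x,\xi\rangle|\le\|x\|\|\chi\xi\|$. Thus
$$\|x\cdot\xi\|_*\le2\|x\|q_\theta(\xi)+\dist\big((1-\chi)x,\bar\theta\cD_+\big)\|\xi\|.$$
In the same way, using $\bar\varphi\cD_-\subseteq\cD_-$,
$$\|\xi\cdot x\|_*\le2\|x\|q_\theta(\xi)+\dist\big((1-\chi)x,\theta\cD_-\big)\|\xi\|.$$
Both distances tend to $0$ by \eqref{res} and \eqref{off}.
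\end{proof}

The next lemma uses the hypothesis that the compression is isometric.

\begin{lemma}\label{l32}
Let $\theta\in\Sigma$ and $\delta>0$, and let $\mathcal S$ be the set of $\xi\in\cH$ with $\|\xi\|\le1$, $\dist(\theta\xi,\cH)\le\delta$ and $\dist(\bar\theta\xi,\cH)\le\delta$. Then every $h\in L^1$ with $\|h\|_*\le1$ is a $\|\cdot\|_*$-limit of convex combinations of functions $\xi\cdot\eta$ with $\xi,\eta\in\mathcal S$.
\end{lemma}

\begin{proof}
Let $\varphi\in\fA$ have norm one. Since $\|T_\varphi T_\theta^2\|=\|\varphi\theta^2\|_\infty=1$, there are unit vectors $x_n\in\cH$ with $\|T_\varphi T_\theta^2x_n\|\to1$. Put $\xi_n=T_\theta x_n$ and $\eta_n=T_\theta T_\varphi x_n$. Each of these sequences has the form $\zeta_n=T_\theta u_n$ with $\|u_n\|\le1$ and $\|T_\theta\zeta_n\|\to1$. Hence $\|\zeta_n\|\to1$, and
\begin{gather*}
\dist(\theta\zeta_n,\cH)^2=\|\zeta_n\|^2-\|T_\theta\zeta_n\|^2\to0,\\
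\dist(\bar\theta\zeta_n,\cH)^2\le\|\zeta_n-\theta u_n\|^2=\|u_n\|^2-\|\zeta_n\|^2\to0.
\end{gather*}
So $\xi_n,\eta_n\in\mathcal S$ for large $n$, and $\int\varphi\,(\xi_n\cdot\eta_n)\,d\mu=\|\eta_n\|^2\to1$. Since $\fA$ is the dual of $(L^1,\|\cdot\|_*)$, the Hahn--Banach theorem finishes the proof.
\end{proof}

We pass from convex combinations to a single pair of vectors by choosing phases at random. For $0<t<\frac12$ define the seminorm
$$N_t(h)=\inf\Big\{\int(1-t\chi)|e|\,d\mu: e\equiv h\Big\},$$
so that $(1-t)\|h\|_*\le N_t(h)\le\|h\|_*$. For $e\in L^1$ and $\xi,\eta\in\cH$ put
$$\nu(e,\xi,\eta)=\|e\|_1+\tfrac12(\|\xi\|^2+\|\eta\|^2).$$

\begin{lemma}\label{l33}
Let $0<t<\frac12$, $h\in L^1$, $\varepsilon>0$, and let $F\subseteq\cH$ be finite. There are $e\in\chi L^1$ and $\xi,\eta\in\cH$ with $p_F(\xi),p_F(\eta)<\varepsilon$ and
\begin{equation}\label{step}
N_t(h-e-\xi\cdot\eta)+(1-2t)\,\nu(e,\xi,\eta)<(1-t^2)N_t(h)+\varepsilon.
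\end{equation}
\end{lemma}

\begin{proof}
Let $\theta\in\Sigma$ and $0<\delta<1$; both will be chosen at the end. The constants implied by $O(\cdot)$ depend only on $t$ and $h$. Choose $e'\equiv h$ with $\int(1-t\chi)|e'|\,d\mu<N_t(h)+\delta$. Put $e=\chi e'$, $e_0=e'-e$ and $m=\|e_0\|_1$. Then
\begin{equation}\label{opt}
(1-t)\|e\|_1+m<N_t(h)+\delta.
\end{equation}
Since $N_t(h)\le(1-t)\|e\|_1+N_t(e_0)$, we have $N_t(e_0)>m-\delta$.

By Lemma \ref{l32} there are finitely many numbers $m_j\ge0$ with sum $m$ and vectors $\xi_j,\eta_j\in m_j^{1/2}\mathcal S$ such that $g=\sum_j\xi_j\cdot\eta_j$ satisfies $\|e_0-g\|_*<\delta$. Put $a=(\sum_j|\xi_j|^2)^{1/2}$ and $b=(\sum_j|\eta_j|^2)^{1/2}$. Then $|g|\le ab$ and $\|a\|_2^2,\|b\|_2^2\le m$. Hence
$$m-2\delta<N_t(g)\le\int(1-t\chi)\frac{a^2+b^2}2\,d\mu\le m-\frac t2\int\chi(a^2+b^2)\,d\mu.$$
So $\int\chi(a^2+b^2)\,d\mu\le4\delta/t$. Together with the definition of $\mathcal S$, this gives
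\begin{equation}\label{qsum}
\sum_j\big(q_\theta(\xi_j)^2+q_\theta(\eta_j)^2\big)\le4\delta/t+4m\delta^2=O(\delta).
\end{equation}

Let $\lambda_j$ be independent random variables, uniformly distributed on $\mathbb T$, and put
$$\xi=t^{1/2}\sum_j\lambda_j\xi_j,\qquad\eta=t^{1/2}\sum_j\lambda_j\eta_j.$$
The variables $1$ and $\lambda_j\bar\lambda_k$ $(j\ne k)$ are orthonormal. Thus, pointwise on $\Omega$,
$$\mathbb E|g-\xi\cdot\eta|^2=(1-t)^2|g|^2+t^2\sum_{j\ne k}|\xi_j\cdot\eta_k|^2\le(1-2t+2t^2)a^2b^2.$$
It follows that $\mathbb E\|g-\xi\cdot\eta\|_1\le(1-t+t^2)m$. Also $\mathbb E\|\xi\|^2,\mathbb E\|\eta\|^2\le tm$, and the mean of $q_\theta(\xi)^2+q_\theta(\eta)^2$ is $t$ times the sum in \eqref{qsum}. Since $1-t+t^2+(1-2t)t=1-t^2$, some choice of the $\lambda_j$ satisfies
\begin{multline}\label{real}
\|g-\xi\cdot\eta\|_1+\frac{1-2t}2(\|\xi\|^2+\|\eta\|^2)+\delta^{-1/2}\big(q_\theta(\xi)^2+q_\theta(\eta)^2\big)\\
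\le(1-t^2)m+O(\delta^{1/2}).
\end{multline}
In particular $\|\xi\|,\|\eta\|=O(1)$ and $q_\theta(\xi),q_\theta(\eta)=O(\delta^{1/4})$.

We have $N_t(h-e-\xi\cdot\eta)\le\delta+\|g-\xi\cdot\eta\|_1$ and $1-2t\le(1-t^2)(1-t)$. By \eqref{real} and \eqref{opt}, the left side of \eqref{step} is therefore at most
$$(1-t^2)\big(m+(1-t)\|e\|_1\big)+O(\delta^{1/2})\le(1-t^2)N_t(h)+O(\delta^{1/2}).$$
By Lemma \ref{l31}, all requirements are met if $\theta$ is large enough and $\delta$ is small enough.
\end{proof}

\begin{proposition}\label{p34}
Let $h\in L^1$, $\varepsilon>0$, and let $F\subseteq\cH$ be finite. There are $e\in\chi L^1$ and $\xi,\eta\in\cH$ such that
$$\|h-e-\xi\cdot\eta\|_*<\varepsilon,\qquad\nu(e,\xi,\eta)<\|h\|_*+\varepsilon,\qquad p_F(\xi),\,p_F(\eta)<\varepsilon.$$
\end{proposition}

\begin{proof}
Choose $t$ with $\|h\|_*/(1-2t)<\|h\|_*+\varepsilon/2$, and then $n$ with $(1-t^2)^n\|h\|_*/(1-t)<\varepsilon/2$. Let $\varepsilon_1>0$ and $h_0=h$. For $k=1,\dots,n$, apply Lemma \ref{l33} to $h_{k-1}$, $\varepsilon_1$ and the set $F\cup\{\xi_j,\eta_j:j<k\}$. Call the result $e_k,\xi_k,\eta_k$, and put $h_k=h_{k-1}-e_k-\xi_k\cdot\eta_k$. By \eqref{step},
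$$N_t(h_n)\le(1-t^2)^n\|h\|_*+n\varepsilon_1,\qquad
(1-2t)\sum_k\nu(e_k,\xi_k,\eta_k)\le\|h\|_*+n\varepsilon_1.$$
For $j\ne k$, the numbers $\|\xi_j\cdot\eta_k\|_*$, $|\langle\xi_j,\xi_k\rangle|$ and $|\langle\eta_j,\eta_k\rangle|$ are less than $\varepsilon_1$. So $e=\sum e_k$, $\xi=\sum\xi_k$ and $\eta=\sum\eta_k$ satisfy
\begin{gather*}
\|h-e-\xi\cdot\eta\|_*\le\frac{N_t(h_n)}{1-t}+n^2\varepsilon_1,\\
\nu(e,\xi,\eta)\le\sum_k\nu(e_k,\xi_k,\eta_k)+n^2\varepsilon_1,
\end{gather*}
and $p_F(\xi),p_F(\eta)\le n\varepsilon_1$. It remains to take $\varepsilon_1$ small.
\end{proof}

The definition of $\beta(X)$ involves only pairs with $x\cdot y\equiv0$, whereas our constructions are approximate. The following theorem closes this gap. It is essential that both vectors move only a little.

\begin{theorem}\label{t35}
If $x,y\in\cH$ and $\|x\cdot y\|_*<\delta$, then there are $x',y'\in\cH$ with $x'\cdot y'\equiv0$ and $\|x-x'\|,\|y-y'\|\le16\delta^{1/2}$.
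\end{theorem}

\begin{proof}
It suffices to achieve $\|x'\cdot y'\|_*<\delta/4$ with $\|x-x'\|,\|y-y'\|\le8\delta^{1/2}$. Repeating this step then produces two Cauchy sequences whose limits are as required.

Apply Proposition \ref{p34} with $h=x\cdot y$, $F=\{x,y\}$ and a small $\varepsilon$, and put $x_0=x+\xi$ and $y_0=y-\eta$. We obtain $e\in\chi L^1$ with
$$\|e\|_1<\delta,\qquad\|x_0\cdot y_0-e\|_*<\delta/4,\qquad\|x-x_0\|,\|y-y_0\|<(2\delta)^{1/2}.$$
We first remove the part of $e$ that can be corrected by moving just one vector. Define successively
\begin{align*}
E_+&=\{|x_0\cdot r_+|^2>|e|\},& k_+&=\chi_{E_+}\,\bar e/(r_+\cdot x_0),& y_1&=y_0-P(k_+r_+),\\
E_-&=\{|r_-\cdot y_1|^2>|e|\},& k_-&=\chi_{E_-}\,e/(r_-\cdot y_1),& x_1&=x_0-P(k_-r_-).
\end{align*}
Since $|k_\pm|^2\le|e|$, each vector moves by at most $\delta^{1/2}$. The sets $E_\pm\subseteq\Omega_\pm$ are disjoint. By Lemma \ref{l22}(2),
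$$x_0\cdot y_1\equiv x_0\cdot y_0-\chi_{E_+}e,\qquad x_1\cdot y_1\equiv x_0\cdot y_1-\chi_{E_-}e.$$
Hence $e_1=(1-\chi_{E_+}-\chi_{E_-})e$ satisfies $\|x_1\cdot y_1-e_1\|_*<\delta/4$.

Now apply Lemma \ref{l24} to $x_1,y_1,e_1$. On the set $\{e_1\ne0\}$,
$$|x_1\cdot r_+|\le|e|^{1/2}+|x_1-x_0|,\qquad|y_1\cdot r_-|\le|e|^{1/2}.$$
So the function $s$ of that lemma has $\|s\|_2^2\le\delta+4\delta+\delta$. For large $\theta$, the vectors $x'=P\xi(\theta,1)$ and $y'=P\eta(\theta,1)$ satisfy $\|x'\cdot y'\|_*<\delta/4$. They are within $(\sqrt2+1+2\sqrt6)\delta^{1/2}<8\delta^{1/2}$ of $x$ and $y$ respectively.
\end{proof}

\begin{corollary}\label{c36}
If $X\in\BH$, $x,y\in\cH$ and $\|x\|,\|y\|\le R$, then
$$|\langle Xx,y\rangle|\le\beta(X)\|x\|\|y\|+600R\|X\|\,\|x\cdot y\|_*^{1/2}.$$
\end{corollary}

\begin{proof}
Take $x',y'$ from Theorem \ref{t35}. By \eqref{beta}, $|\langle Xx',y'\rangle|\le\beta(X)\|x'\|\|y'\|$. Since $\beta(X)\le\|X\|$, replacing $x',y'$ by $x,y$ changes each side by at most $16\delta^{1/2}(2R+16\delta^{1/2})\|X\|$. Let $\delta$ decrease to $\|x\cdot y\|_*$, which is at most $R^2$.
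\end{proof}

\section{Isometric compressions are hyperreflexive}

We first compare an operator with its symbol $\Psi(X)$. Consider the quadratic forms $Q_\pm(x)=\|x\|^2+\|\chi_\pm x\|^2$.

\begin{proposition}\label{p41}
Assume (i), (ii) and (iii). Let $X\in\BH$, $x,y\in\cH$ and $e\in\chi L^1$, with $\|x\|^2+\|y\|^2+\|e\|_1\le R^2$. Then
\begin{multline*}
\Big|\langle Xx,y\rangle-\int\Psi(X)e\,d\mu\Big|\le\beta(X)\Big(\frac{Q_+(x)+Q_-(y)}2+\|e\|_1\Big)\\
+1800R\|X\|\,\|x\cdot y-e\|_*^{1/2}.
\end{multline*}
\end{proposition}

\begin{proof}
Take $s,\xi,\eta$ from Lemma \ref{l24}. We have $\|s\|_2^2\le\|e\|_1+\|\chi_+x\|^2+\|\chi_-y\|^2\le R^2$, so $\|\xi\|,\|\eta\|\le3R$. By Corollary \ref{c36},
$$|\langle XP\xi,P\eta\rangle|\le\tfrac12\beta(X)(\|\xi\|^2+\|\eta\|^2)+1800R\|X\|\,\|(P\xi)\cdot(P\eta)\|_*^{1/2}.$$
Apply $\Lambda$ and use parts (2), (3) and (4) of Lemma \ref{l24}.
\end{proof}

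\begin{theorem}\label{t42}
Assume (i), (ii) and (iii). Then $\kappa(\cA)\le4$. If $\cH$ is invariant under $\fA$, then $\kappa(\cA)\le2+\sqrt2$.
\end{theorem}

\begin{proof}
Let $X\in\BH$, and write $\beta=\beta(X)$ and $\psi=\Psi(X)$. Since $\cA$ is $\sigma$-weakly closed, duality with the trace class gives the distance formula
\begin{equation}\label{dual}
\dist(X,\cA)=\sup\Big\{\Big|\sum_{j\ge1}\langle Xx_j,y_j\rangle\Big|:\ \sum_{j\ge1}\|x_j\|\|y_j\|\le1,\ \sum_{j\ge1}x_j\cdot y_j\equiv0\Big\}.
\end{equation}
Fix such vectors and put $m_j=\|x_j\|\|y_j\|$. Given $\rho>0$, we may assume after rescaling that $\|x_j\|^2=\rho m_j$ and $\|y_j\|^2=m_j/\rho$. Fix $n$ and put $\tau_n=\sum_{j>n}m_j$, so that $\|\sum_{j\le n}x_j\cdot y_j\|_*\le\tau_n$.

Let $\varepsilon>0$. For $j=1,\dots,n$ in turn, choose $e_j,\xi_j,\eta_j$ by Proposition \ref{p34} with
$$h=x_j\cdot y_j,\qquad F=\{x_j,y_j\}\cup\{\xi_k,\eta_k:k<j\}.$$
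Below, $o(1)$ denotes a quantity that tends to $0$ with $\varepsilon$, for fixed $n$. We have $\nu(e_j,\xi_j,\eta_j)\le m_j+o(1)$. Since $\|\chi\xi_j\|,\|\chi\eta_j\|<\varepsilon$, it follows that
\begin{equation}\label{cost}
\frac{Q_+(\xi_j)+Q_-(\eta_j)}2+\|e_j\|_1\le m_j+o(1).
\end{equation}

For either choice of sign, $\|(x_j\pm\xi_j)\cdot(y_j\mp\eta_j)-e_j\|_*<3\varepsilon$. Apply Proposition \ref{p41} to these two pairs and average. The mixed terms cancel, and \eqref{cost} gives
\begin{multline}\label{first}
\Big|\langle Xx_j,y_j\rangle-\langle X\xi_j,\eta_j\rangle-\int\psi e_j\,d\mu\Big|\\
\le\beta\Big(\frac{Q_+(x_j)+Q_-(y_j)}2+m_j\Big)+o(1).
\end{multline}

Next let $\lambda_1,\dots,\lambda_n\in\{-1,1\}$, and put $\xi=\sum\lambda_j\xi_j$, $\eta=\sum\lambda_j\eta_j$ and $e=-\sum e_j$. By the choice of the sets $F$,
$$\|\xi\cdot\eta-e\|_*\le\Big\|\sum_{j\le n}(\xi_j\cdot\eta_j+e_j)\Big\|_*+o(1)\le\tau_n+o(1),$$
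and $\|\xi\|^2+\|\eta\|^2+\|e\|_1\le2+o(1)$. Apply Proposition \ref{p41} with $R=2$ and average over all choices of the signs. By \eqref{cost},
\begin{equation}\label{second}
\Big|\sum_{j\le n}\Big(\langle X\xi_j,\eta_j\rangle+\int\psi e_j\,d\mu\Big)\Big|\le\beta+3600\|X\|\tau_n^{1/2}+o(1).
\end{equation}

Sum \eqref{first} over $j\le n$ and add \eqref{second}. Letting $\varepsilon\to0$ and then $n\to\infty$, we obtain
$$\Big|\sum_{j\ge1}\langle Xx_j,y_j\rangle\Big|\le\beta\Big(2+\sum_{j\ge1}\frac{Q_+(x_j)+Q_-(y_j)}2\Big).$$
With $\rho=1$ the last sum is at most $2$. If $\cH$ is invariant, then $\chi_-=0$ and the sum is at most $\rho+1/(2\rho)$, which equals $\sqrt2$ for $\rho=1/\sqrt2$. Both assertions now follow from \eqref{dual}.
\end{proof}

To remove (iii) we use a standard averaging argument (cf.\ \cite{ros}).

\begin{lemma}\label{l43}
Let $\cA=\bigoplus_j\cA_j$ be the $\ell^\infty$-direct sum of countably many unital algebras with $\kappa(\cA_j)\le\kappa$. Then $\kappa(\cA)\le\kappa+2$.
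\end{lemma}

\begin{proof}
Let $Q$ be the projection onto the sum of any set of the underlying spaces, and let $V=2Q-I$. Both $Q$ and $I-Q$ lie in $\operatorname{Lat}\cA$, so
$$\|X-VXV\|=2\|XQ-QX\|\le2\beta(X,\cA).$$
Averaging over $Q$ shows that the block diagonal part $\bigoplus X_j$ of $X$ is within $2\beta(X,\cA)$ of $X$. Moreover $\beta(X_j,\cA_j)\le\beta(X,\cA)$. Approximating each $X_j$ from $\cA_j$ proves the claim.
\end{proof}

\begin{corollary}\label{c44}
Assume only (i) and (ii). Then $\kappa(\cA)\le6$, and $\kappa(\cA)\le4+\sqrt2$ if $\cH$ is invariant under $\fA$.
\end{corollary}

\begin{proof}
As in Lemma \ref{l21}, $\bigcap_\theta\theta\fA$ is a weak* closed ideal of $L^\infty$. Write it as $\chi_EL^\infty$. It contains every ideal of $L^\infty$ that lies in $\fA$. For $f\in\chi_EL^\infty$ and $x\in\cH$, multiplicativity gives
$$\|T_fx\|^2=\langle T_{\bar f}T_fx,x\rangle=\langle T_{|f|^2}x,x\rangle=\|fx\|^2,$$
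so $fx\in\cH$. Hence $\cA=\cA_0\oplus\cA_1$, where $\cA_0$ is an abelian von Neumann algebra on $\chi_E\cH$ and $\cA_1$ is the compression of $(1-\chi_E)\fA$ to $(1-\chi_E)\cH$. Either summand may be absent. We have $\kappa(\cA_0)\le3$ by \cite{ros}. The algebra $\cA_1$ satisfies (i), (ii) and (iii) over $\Omega\setminus E$. Now apply Theorem \ref{t42} and Lemma \ref{l43}.
\end{proof}

\section{Subnormal operators and commuting contractions}

Let $D$ be the polydisc $\mathbb D^n$ or the unit ball $\mathbb B_n$, and let $\Gamma$ be the torus $\mathbb T^n$ or the unit sphere respectively. By an \emph{isometric functional calculus} we mean a unital isometric weak* continuous homomorphism $\pi:H^\infty(D)\to\BH$. We say that $\pi$ has a \emph{boundary dilation} if there is a commuting normal tuple $U$ on some $\cK\supseteq\cH$, with joint spectrum in $\Gamma$, such that $\pi(p)=Pp(U)|_{\cH}$ for all polynomials $p$. By the theorems of Sz.-Nagy and And\^o (cf.\ \cite{snf}), this is automatic for $D=\mathbb D$ and $D=\mathbb D^2$.

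For the sphere we use two known results.

(a) A measure $\lambda$ on the sphere is a Henkin measure if $\int p_k\,d\lambda\to0$ for every bounded sequence in the ball algebra that tends to $0$ pointwise on $\mathbb B_n$. Every measure that is absolutely continuous with respect to a Henkin measure is again a Henkin measure (Henkin; cf.\ \cite[Chapter 9]{rud}).

(b) For every probability measure $\mu$ on the sphere, the unimodular functions in the weak* closure of the polynomials generate $L^\infty(\mu)$ as a von Neumann algebra (Aleksandrov \cite{ale}; cf.\ \cite[Section 2]{de}).

The next lemma is of a standard kind. We include a proof for completeness.

\begin{lemma}\label{l51}
If an isometric functional calculus $\pi$ has a boundary dilation, then $\pi(H^\infty(D))$ is an isometric compression for which (i), (ii) and (iii) hold.
\end{lemma}

\begin{proof}
We may assume that $\cH$ generates $\cK$ under $U$ and $U^*$. Let $\mu$ be a scalar spectral probability measure of $U$, so that $L^\infty=L^\infty(\mu)$ acts faithfully and $\cK=[L^\infty\cH]$. Call a sequence of polynomials \emph{null} if it is bounded on $D$ and tends to $0$ pointwise there. We claim that every null sequence $(p_k)$ tends to $0$ weak* in $L^\infty$. It suffices to show that $p_kx\to0$ weakly in $\cK$ for each $x\in\cH$.

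For the ball, $|x|^2\mu$ is a Henkin measure because $\pi$ is weak* continuous. By (a), so is $(x\cdot y)\mu$ for every $y\in\cK$, and the claim follows.

For the polydisc, suppose that the $p_k$ depend only on the variables $z_j$ with $j\in S$, and use induction on the size of $S$. The case $S=\emptyset$ is trivial. Put $u=\prod_{j\in S}z_j$ and fix $l\ge0$. Repeated use of the splitting $p=p|_{z_j=0}+z_j\tilde p$, which preserves null sequences, gives $p_k=u^lq_k+s_k$. Here $(q_k)$ is null, and $(s_k)$ is a finite sum of fixed monomials times null sequences in fewer variables. Thus, for $x,y\in\cH$,
$$\langle p_kx,u^ly\rangle=\langle\pi(q_k)x,y\rangle+\langle s_kx,u^ly\rangle\to0.$$
Multiplying $p_k$ by monomials, we get $\langle p_kx,U^\alpha y\rangle\to0$ for all $\alpha\in\mathbb Z^S$. The vectors $p_kx$ lie in the closed span of these $U^\alpha y$, so the claim holds.

For $\varphi\in H^\infty(D)$ choose polynomials $p_k\to\varphi$ pointwise, bounded by $\|\varphi\|_\infty$. By the claim, $p_k$ has a weak* limit $\iota(\varphi)\in L^\infty$ which does not depend on the choice. The map $\iota$ is a linear contraction with $T_{\iota(\varphi)}=\pi(\varphi)$, so it is isometric. Both weak* topologies are metrizable on bounded sets. If $\varphi_k\to0$ weak*, we can therefore choose a null sequence $(p_k)$ with $p_k-\iota(\varphi_k)\to0$ weak*, and then $\iota(\varphi_k)\to0$. By the Krein--\v Smulian theorem, $\iota$ is weak* continuous and has weak* closed range $\fA$. Hence $\iota$ is multiplicative, $\fA$ is the weak* closure of the polynomials, and (ii) holds.

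Condition (i) is clear for the torus and follows from (b) for the sphere. Finally, $\fA\cong H^\infty(D)$ is infinite dimensional and has no nontrivial idempotents, so (iii) holds.
\end{proof}

Theorem \ref{t42} and Lemma \ref{l51} give the following result. For $D=\mathbb D$ it is a quantitative form of the theorem of Brown and Chevreau \cite{bc}.

\begin{theorem}\label{t52}
Let $\pi:H^\infty(D)\to\BH$ be an isometric functional calculus. Suppose that $D=\mathbb D$, or that $D=\mathbb D^2$, or more generally that $\pi$ has a boundary dilation. Then
$$\dist\big(X,\pi(H^\infty(D))\big)\le4\,\beta\big(X,\pi(H^\infty(D))\big),\qquad\forall X\in\BH.$$
In particular, a commuting pair of contractions with an isometric functional calculus on $H^\infty(\mathbb D^2)$ is reflexive and has a nontrivial common invariant subspace.
\end{theorem}

We can now answer the problem posed in Section 1.

\begin{theorem}\label{t53}
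Every subnormal operator $S\in\BH$ is hyperreflexive. More precisely, if $\cA_S$ is the $\sigma$-weakly closed unital algebra generated by $S$, then
$$\dist(X,\cA_S)\le6\sup\{\|(I-Q)XQ\|:Q\in\operatorname{Lat}S\},\qquad\forall X\in\BH.$$
\end{theorem}

\begin{proof}
Let $\mu$ be a scalar spectral measure of the minimal normal extension $U$ of $S$, and let $P^\infty(\mu)$ be the weak* closure of the polynomials in $L^\infty(\mu)$. We use the structure theory of Sarason \cite{sar2} and of Conway and Olin \cite{co} (cf.\ \cite[Chapters VI and VII]{con}). First, $f\mapsto f(U)|_{\cH}$ is an isometric isomorphism and a weak* homeomorphism of $P^\infty(\mu)$ onto $\cA_S$. Second, there is a countable Borel partition $\{\Delta_j\}_{j\ge0}$ such that
$$P^\infty(\mu)=L^\infty(\mu|_{\Delta_0})\oplus\bigoplus_{j\ge1}P^\infty(\mu|_{\Delta_j}).$$
Here each summand with $j\ge1$ is isometrically isomorphic and weak* homeomorphic to $H^\infty(G_j)$ for a bounded simply connected domain $G_j$, and hence to $H^\infty(\mathbb D)$.

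The indicators of the sets $\Delta_j$ give pairwise orthogonal projections in $\cA_S$ with sum $I$. Thus $\cA_S=\bigoplus_{j\ge0}\cA_j$, where $\cA_0$ is an abelian von Neumann algebra and every other $\cA_j$ is the range of an isometric functional calculus on $H^\infty(\mathbb D)$. We have $\kappa(\cA_0)\le3$ by \cite{ros}, and $\kappa(\cA_j)\le4$ for $j\ge1$ by Theorem \ref{t52}. Lemma \ref{l43} completes the proof.
\end{proof}

Recall that a \emph{spherical isometry} is a commuting tuple $(V_1,\dots,V_n)$ with $\sum_jV_j^*V_j=I$. The last theorem strengthens the reflexivity theorems of \cite{ber2} and \cite{did}.

\begin{theorem}\label{t54}
Every family of commuting isometries and every spherical isometry is hyperreflexive with constant at most $4+\sqrt2$. For the algebra of analytic Toeplitz operators on the Hardy space of $\mathbb D^n$ or $\mathbb B_n$, the constant is at most $2+\sqrt2$.
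\end{theorem}

\begin{proof}
A family of isometries has a strongly dense countable subfamily, which generates the same algebra. A countable commuting family of isometries extends to commuting unitaries \cite{ito}, and a spherical isometry extends to a commuting normal tuple with spectrum in the sphere \cite{ath}. In either case take the minimal extension, acting on $\cK$. Let $L^\infty$ be the von Neumann algebra that it generates, and $\fA$ the weak* closed unital algebra that it generates. Condition (i) is clear in the first case and follows from (b) in the second.

The space $\cH$ is invariant under $\fA$, so $\varphi\mapsto T_\varphi$ is multiplicative. By (i), the increasing union $\bigcup_\theta\bar\theta\cH$ is dense in $\cK$. For $\varphi\in\fA$ and $x\in\cH$,
$$\|\varphi\bar\theta x\|=\|T_\varphi x\|\le\|T_\varphi\|\,\|\bar\theta x\|.$$
Hence $\|\varphi\|_\infty=\|T_\varphi\|$, and (ii) holds. The compression $\cA$ is the $\sigma$-weakly closed unital algebra generated by the given operators, and Corollary \ref{c44} applies.

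For the Hardy spaces we have $\fA=H^\infty(D)$, which satisfies (iii). So Theorem \ref{t42} applies directly.
\end{proof}

\begin{remark}
We do not know the best constants in these theorems, even for the unilateral shift. Condition (i) is needed for the residual subspaces to be $L^\infty$-invariant. For this reason our argument does not decide the hyperreflexivity of an arbitrary subnormal tuple in two or more variables.
\end{remark}

\end{document}
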